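\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\proofstep}[1]{\par\addvspace{\medskipamount}\textit{#1.}\enspace\ignorespaces}
\newcommand{\defined}[1]{\textbf{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mods}{mod}

\theoremstyle{definition}
\newtheorem{mydef}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[mydef]{Theorem}
\newtheorem{proposition}[mydef]{Proposition}
\newtheorem{lemma}[mydef]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\title{Tame algebras and amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

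\begin{abstract}
We prove Elek's conjecture that a finite dimensional algebra is of amenable representation type if and only if it is tame, for all algebras over perfect fields. Over an algebraically closed field, we show that every module over a tame algebra splits into two balanced parts after passing to a submodule of bounded codimension. This yields a hyperfiniteness bound of the optimal order $1/\eps$.
\end{abstract}

\maketitle

\section{Introduction}

Elek \cite{Ele17} carried the notion of hyperfiniteness over from graphs to modules, and used it to define a new representation type. We work with the version of his definition given in \cite{Eck18}.

\begin{mydef}
Let $A$ be a finite dimensional algebra over a field $k$. An \defined{$(\eps,L)$-decomposition} of $M\in\mods A$ is a submodule of codimension at most $\eps\dim_k M$ which is a direct sum of modules of dimension at most $L$. A family of modules is \defined{hyperfinite} if for each $\eps>0$ there is a number $L_\eps$ such that all its members have an $(\eps,L_\eps)$-decomposition. The algebra $A$ is of \defined{amenable representation type} if $\mods A$ is hyperfinite.
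\end{mydef}

Elek conjectured that the amenable algebras are exactly the tame ones \cite[Conjecture~1]{Ele17}, and confirmed this for string algebras and wild Kronecker algebras. Eckert \cite{Eck18} showed that acyclic quivers of extended Dynkin type are amenable over every field, and that wild acyclic quivers are not amenable over finite fields. He went on to prove amenability for tame hereditary and tame concealed algebras \cite{Eck20b} and for clannish algebras \cite{Eck22a}, and obtained partial results for tubular canonical algebras \cite{Eck22b}. In the other direction, he showed that finitely controlled wild algebras are not amenable \cite{Eck20a}. The positive results rest on a detailed knowledge of the indecomposable modules, which is not available for a general tame algebra.

Here we prove both directions of the conjecture. We call a $k$-algebra $A$ tame or wild if $A\otimes_k\bar k$ is so, and we count representation-finite algebras as tame.

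\begin{maintheorem}
Let $A$ be an algebra of finite dimension $a$ over a field $k$.
\begin{enumerate}
\item If $A$ is tame, then it is of amenable representation type.
\item If $k$ is perfect and $A$ is wild, then it is not of amenable representation type.
\item If $k$ is algebraically closed and $A$ is tame, one may take $L_\eps=48a^2/\eps$ for $0<\eps\le1$. If moreover $A$ is representation-infinite, every admissible choice satisfies $L_\eps\ge 1/(a\eps)-1$.
\end{enumerate}
In particular, over a perfect field, $A$ is amenable if and only if it is tame.
\end{maintheorem}

Thus, over an algebraically closed field, the least admissible $L_\eps$ detects the representation type. It is bounded in finite type, of order $1/\eps$ in infinite tame type, and does not exist for small $\eps$ in wild type.

Section~\ref{sec:general} collects some general facts. In Section~\ref{sec:reduction} we reduce an injective copresentation step by step, and use the wildness of the five subspace problem to show that each block appearing on the way is attached to the rest by maps of bounded rank. From this we deduce a separator theorem and part~(3) in Section~\ref{sec:closed}. Part~(1) follows by descent in Section~\ref{sec:descent}, and part~(2) is proved by counting parameters in Section~\ref{sec:wild}.

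\section{Hyperfiniteness and tameness}\label{sec:general}

Modules are finite dimensional left modules, and $a=\dim_kA$ throughout. If $k$ is algebraically closed, the two representation types are defined as follows.
\begin{itemize}
\item $A$ is \defined{tame} if for every $d$ there are finitely many $A$-$k[t]$-bimodules $T_j$, free of finite rank over $k[t]$, such that each indecomposable module of dimension at most $d$ is isomorphic to some $T_j\otimes_{k[t]}k[t]/(t-z)$ with $z\in k$.
\item $A$ is \defined{wild} if there is an $A$-$k\langle u,v\rangle$-bimodule $T$, free of finite rank over $k\langle u,v\rangle$, such that $T\otimes_{k\langle u,v\rangle}-$ preserves indecomposability and sends non-isomorphic modules to non-isomorphic ones.
\end{itemize}
By Drozd's theorem, exactly one of the two holds \cite{Dro80,CB88}.

Write $w(M)$ for the dimension of the injective envelope of $M$. This function is additive on direct sums and monotone under inclusion. Indecomposable injectives have dimension at most $a$, so $\dim M\le w(M)\le a\dim M$.

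The first result is the usual passage from separators to small components. For graphs it goes back to \cite{LT80,EM94}, and it was applied to coefficient quivers in \cite{Eck20a,Eck22a}.

\begin{proposition}\label{prop:recursion}
Suppose that every module $M$ with $w(M)\ge3a$ has a submodule $M'\oplus M''$ of codimension at most $c$ with $w(M'),w(M'')\le\frac23w(M)$. Then, for $L\ge 3a$, every module has a $(3ac/L,L)$-decomposition.
\begin{proof}
Starting from $M$, keep replacing any summand $N$ with $w(N)>L$ by $N'\oplus N''$. The process ends in a direct sum of modules of dimension at most $L$. Among the modules $N$ that get replaced, consider those with $(3/2)^jL<w(N)\le(3/2)^{j+1}L$. None of them descends from another, so their sum in $M$ is direct, and there are at most $(2/3)^jw(M)/L$ of them. Summing over $j\ge0$, we make at most $3w(M)/L\le 3a\dim M/L$ replacements. Each lowers the dimension by at most~$c$.
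\end{proof}
\end{proposition}

\begin{proposition}\label{prop:lower}
If $k$ is algebraically closed and $A$ is representation-infinite, then every admissible $L_\eps$ is at least $1/(a\eps)-1$.
\begin{proof}
The lengths of the indecomposable modules are unbounded \cite{Roi68}, and if there is an indecomposable of length $\ell>1$, there is one of length $\ell-1$ \cite{Bon13}. So every length occurs. Put $\ell=\lceil1/(a\eps)\rceil-1$; we may assume $\ell\ge1$. An indecomposable $M$ of length $\ell$ has $\dim M\le a\ell<1/\eps$, so its only submodule of codimension at most $\eps\dim M$ is $M$ itself. Hence $L_\eps\ge\ell$.
\end{proof}
\end{proposition}

\begin{lemma}\label{lem:kernel}
Let $\varphi\colon\bigoplus_iN_i\to M$ be a homomorphism. There are submodules $N_i'\subseteq N_i$ such that $\varphi$ is injective on $\bigoplus_iN_i'$ and this sum has codimension at most $a\dim\ker\varphi$ in $\bigoplus_iN_i$.
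\begin{proof}
Let $z=\dim\ker\varphi$. The linear forms supported on a single summand span the dual space, so $z$ of them, say $\mu_1,\dots,\mu_z$, separate the points of $\ker\varphi$. Take the submodule $\{n\colon\mu_j(An)=0\text{ for all }j\}$.
\end{proof}
\end{lemma}

In the next two sections, tameness enters only through the following form of the standard bound on the number of parameters (compare \cite{Pen91}).

\begin{lemma}\label{lem:parameters}
Let $k$ be algebraically closed and $A$ tame. Let $I,I'$ be injective modules and $\Omega\subseteq\Hom_A(I,I')$ an affine subspace. If every orbit of $\Aut I\times\Aut I'$ meets $\Omega$ in dimension at most $d$, then $\dim\Omega\le d+\dim I$.
\begin{proof}
A map $y\colon I\to I'$ is the direct sum of a minimal injective copresentation of $\ker y$, an isomorphism, and a map with source zero. By the Krull--Schmidt theorem, its orbit is therefore determined by the isomorphism class of $\ker y$.

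By tameness, the modules of dimension at most $\dim I$ are covered by finitely many algebraic families $(M_z)_{z\in k^p}$ with $p\le\dim I$. For each family, the set $\{(y,z)\in\Omega\times k^p\colon\ker y\cong M_z\}$ is constructible by Chevalley's theorem. Its fibres over $k^p$ have dimension at most $d$, so it has dimension at most $d+\dim I$. The projections of these sets cover $\Omega$.
\end{proof}
\end{lemma}

\section{Reduction of injective copresentations}\label{sec:reduction}

In this section $k$ is algebraically closed. Fix a homomorphism $x\colon I^0\to I^1$ of injective modules, and put
\[H=\End_A(I^0)\times\End_A(I^1),\qquad V=\Hom_A(I^0,I^1).\]
Composition makes $V$ an $H$-bimodule, and $\delta(g)=xg-gx$ defines a derivation $H\to V$. The \defined{size} of an idempotent $e\in H$ is $|e|=\dim eI^0$.

We write $\rk v$ for the rank of $v\in V$ as a $k$-linear map, and call $v$ \defined{thin} if $\rk v\le a$. Thin elements stay thin when multiplied by $H$ on either side. They span $V$, since a map into an indecomposable summand of $I^1$ is thin.

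\begin{mydef}
A \defined{stage} is a pair $(R,B)$, consisting of a unital subalgebra $R\subseteq H$ and an $R$-subbimodule $B\subseteq V$, with the following properties.
\begin{enumerate}
\item[(S1)] $\delta(R)\subseteq B$.
\item[(S2)] $B$ is spanned by its thin elements.
\item[(S3)] If $r\ge1$, $y,y'\in x1_r+\Mat_r(B)$ and $\gamma\in\Mat_r(H)$ satisfy $\gamma y=y'\gamma$, then $\gamma\in\Mat_r(R)$.
\end{enumerate}
A \defined{model} of an idempotent $e\in R$ is an element $s\in eVe$ with $s-exe\in B$.
\end{mydef}

For example, $(H,V)$ is a stage. One should think of $B$ as the part of the matrix $x$ not yet reduced, and of $R$ as the transformations preserving the reduced part. Note that orthogonal idempotents $f,f'\in R$ satisfy
\begin{equation}\label{eq:offdiag} fxf'=f\delta(f')\in B.\end{equation}

The next lemma is a coordinate-free form of one step of Belitskii's algorithm \cite{Bel00,Ser00}. Its cases are the regularisation, edge reduction and loop reduction of the theory of bocses \cite{Dro80,CB88}. That blocks are joined by single ``links'' in this algorithm is known from \cite{XZ01}.

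\begin{lemma}\label{lem:step}
Let $(R,B)$ be a stage with $B\ne0$. There is a stage $(R',B')$ with $B'\subsetneq B$, and a complete set of primitive orthogonal idempotents of $R'$, each member $e$ of which has the following form. It is a sum $e_1+\dots+e_\ell$ of orthogonal primitive idempotents of $R$, and for each partial sum $f=e_1+\dots+e_j$ it has a model $s$ at the stage $(R',B')$ with $\rk(sf-fs)\le a$.
\begin{proof}
Let $J$ be the radical of $R$. The bimodule $B/(JB+BJ)$ is semisimple and non-zero. By (S2), $B$ is spanned by thin elements of the form $e'be''$ with $e',e''$ primitive idempotents. As $k$ is algebraically closed, each of these generates a simple or zero subbimodule of the quotient. So the quotient is a direct sum of simple bimodules generated by the classes of thin elements $b_1,\dots,b_p$. Put
\[B'=JB+BJ+\sum_{i\ge2}Rb_iR,\qquad R'=\{g\in R\colon\delta(g)\in B'\}.\]
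Then $Q=B/B'$ is simple, $R'$ is a subalgebra, and $(R',B')$ satisfies (S1) and (S2). For (S3), let $y=x1_r+\beta$ and $y'=x1_r+\beta'$ with $\beta,\beta'\in\Mat_r(B')$, and let $\gamma y=y'\gamma$. Then $\gamma\in\Mat_r(R)$ by (S3) for $(R,B)$. The matrix $(\delta(\gamma_{ij}))=\gamma\beta-\beta'\gamma$ therefore has entries in $B'$, so $\gamma\in\Mat_r(R')$.

Let $\bar\delta\colon R\to Q$ be the induced derivation; its kernel is $R'$. Since $JQ=QJ=0$, its restriction to $J$ is a map of bimodules, and so is surjective or zero.

\proofstep{Case $\bar\delta(J)=Q$}
Here $R=R'+J$, so primitive idempotents of $R'$ are primitive in $R$. Take $\ell=1$ and $s=exe$.

\proofstep{Case $\bar\delta(J)=0$}
Write $R=\Sigma\oplus J$ with $\Sigma=\prod_i\End_k(U_i)$. Derivations of $\Sigma$ are inner, so there is $q\in Q$ with $\bar\delta(\sigma)=q\sigma-\sigma q$ for $\sigma\in\Sigma$. Thus $R'=\Sigma'\oplus J$, where $\Sigma'$ is the centraliser of $q$ in $\Sigma$. We have $Q\cong\Hom_k(U,U')$ for two of the spaces $U_i$, possibly the same one. Hence the $U_i$ and $q$ form a representation of a quiver with a single arrow, and $\Sigma'$ is its endomorphism algebra.

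Choose bases in which $q$ is in rank normal form or, if the arrow is a loop, in Jordan normal form. The projections onto the basis vectors are orthogonal primitive idempotents of $R$. The projections onto the indecomposable blocks form a complete set of primitive orthogonal idempotents of $\Sigma'$, and hence of $R'$. Each of them is a sum $e=e_1+\dots+e_\ell$, numbered so that $e_iqe_{i'}=0$ unless $i'\in\{i,i+1\}$.

For $j=\ell$ take $s=exe$. For $j<\ell$ put $f'=e-f$. By \eqref{eq:offdiag}, the classes of $f'xf$ and $fxf'$ in $Q$ are $f'qf=0$ and $fqf'=e_jqe_{j+1}$. The space $e_jQe_{j+1}$ has dimension at most one, so by (S2) the latter class is represented by a thin $b\in e_jBe_{j+1}$. Then $s=fxf+f'xf'+b$ is a model of $e$, and $sf-fs=-b$.
\end{proof}
\end{lemma}

The following proposition is the heart of the proof. Its point is that the bound depends neither on the stage nor on the size of $e$.

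\begin{proposition}\label{prop:five}
Let $A$ be tame, $(R,B)$ a stage, $e\in R$ a primitive idempotent and $s$ a model of $e$. Then $Re$ is spanned by elements $g$ with $\rk(xg-gs)\le5a$, and $eR$ is spanned by elements $h$ with $\rk(hx-sh)\le5a$.
\begin{proof}
Let $J$ be the radical of $R$, so that $eRe=ke\oplus eJe$. For $g\in Re$ put $\partial g=xg-gs$. We have $\partial g=\delta(g)+g(ex-s)$, which lies in $Be$ by (S1) and \eqref{eq:offdiag}. Suppose the first assertion fails. Then there is a linear form $\lambda\ne0$ on $Re$ vanishing on all $g$ with $\rk\partial g\le5a$.

\proofstep{Step 1: An extremal choice}
The \defined{depth} of $0\ne b\in B$ is the largest $i\ge 0$ with $b\in BJ^i$. Consider all $g\in Re$ with $\lambda(g)\ne0$ and all ways of writing
\[\partial g=b_1+\dots+b_m\]
with thin $b_i\in Be$; such expressions exist by (S2). Choose one with $m$ minimal and, subject to this, with the sum of the depths maximal. Then $m\ge6$ and all $b_i$ are non-zero. Number them so that $b_m$ has the least depth. We claim that for $j<m$, $\nu\in eJe$ and $g'\in Re$,
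\begin{equation}\label{eq:extremal}
\partial g'\in Rb_j\nu+\sum_{l\ne i}Rb_l\ \text{ for some }i\in\{j,m\}\quad\Longrightarrow\quad\lambda(g')=0.
\end{equation}
Indeed, left multiplication by $R$ does not lower the depth, and $b_j\nu$ is zero or deeper than both $b_j$ and $b_m$. So $\partial g'$ is a sum of fewer than $m$ thin elements of $Be$, or of $m$ thin elements with a larger sum of depths.

\proofstep{Step 2: A family of maps and an invariant}
Fix $n\ge1$. Let $\xi=(\xi_1,\dots,\xi_5)$ run through the tuples of $n\times2n$ matrices over $k$ of the form $\xi_j=(1_n\ \,Z_j)$. Let $C_\xi$ be the $5n\times2n$ matrix over $B$ whose $j$-th block of $n$ rows is $\xi_jb_j$. The element $x_s=s+(1-e)x(1-e)$ lies in $x+B$, so
\[y_\xi=\begin{pmatrix}x1_{5n}&C_\xi\\0&x_s1_{2n}\end{pmatrix}\in x1_{7n}+\Mat_{7n}(B).\]
These matrices form an affine subspace $\Omega\subseteq\Hom_A((I^0)^{7n},(I^1)^{7n})$ of dimension~$5n^2$.

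Consider the left $R$-modules $F_0=\sum_{l<m}Rb_l$ and $F_j=\sum_{l<m,\,l\ne j}Rb_l$ for $1\le j\le5$. Define spaces of column vectors
\[W_j(\xi)=\{u\in(Re)^{7n}\colon y_\xi u-us\in F_j^{7n}\}\qquad(0\le j\le5).\]
Then $\mathbf W(\xi)=(W_0(\xi);W_1(\xi),\dots,W_5(\xi))$ is a vector space with five subspaces. If $\gamma y_\xi=y_{\xi'}\gamma$ for an invertible $\gamma\in\Mat_{7n}(H)$, then $\gamma$ and $\gamma^{-1}$ have entries in $R$ by (S3). Since $y_{\xi'}\gamma u-\gamma us=\gamma(y_\xi u-us)$, multiplication by $\gamma$ is an isomorphism $\mathbf W(\xi)\to\mathbf W(\xi')$.

\proofstep{Step 3: The system $\mathbf K(\xi)=(k^{2n};\ker\xi_1,\dots,\ker\xi_5)$ is a direct summand of $\mathbf W(\xi)$}
Write column vectors as $u=(u',u'')$, with $5n$ and $2n$ entries. For $v\in k^{2n}$ put $\iota(v)=(0,ve)$. As $x_se=s$, we get
\[y_\xi\iota(v)-\iota(v)s=\bigl((\xi_1v)b_1,\dots,(\xi_5v)b_5,\,0\bigr).\]
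So $\iota$ is a morphism $\mathbf K(\xi)\to\mathbf W(\xi)$. For $u\in W_0(\xi)$ let $\pi(u)$ be the vector $v\in k^{2n}$ with $eu''\equiv ve$ modulo $eJe$. Then $\pi\iota=\mathrm{id}$, and it remains to show that $\xi_j\pi(u)=0$ for $u\in W_j(\xi)$, $1\le j\le 5$.

Fix a row in the $j$-th block. Let $g'\in Re$ be the entry of $u'$ and $c\in k$ the entry of $\xi_j\pi(u)$ in this row. Since $b_j=b_je$, the corresponding entry of $y_\xi u-us$ is
\[\partial g'+cb_j+b_j\nu\in F_j\]
for some $\nu\in eJe$. It follows that $\partial g'\in Rb_j\nu+\sum_{l\ne m}Rb_l$, so $\lambda(g')=0$ by \eqref{eq:extremal}. It also follows that
\[\partial(g'+cg)=\partial g'+cb_j+c\sum_{l\ne j}b_l\in Rb_j\nu+\sum_{l\ne j}Rb_l,\]
so $\lambda(g'+cg)=0$ by \eqref{eq:extremal}. As $\lambda(g)\ne0$, we obtain $c=0$.

\proofstep{Step 4: Counting parameters}
By Steps 2 and 3 and the Krull--Schmidt theorem, $\mathbf K(\xi)$ takes only finitely many isomorphism types while $y_\xi$ stays in one orbit. The map $y_\xi\mapsto(\ker\xi_j)_j$ embeds $\Omega$ into a product of Grassmannians, where the isomorphism types are the $\GL_{2n}(k)$-orbits. Hence each orbit of maps meets $\Omega$ in dimension at most $4n^2$. Lemma~\ref{lem:parameters} gives $5n^2\le4n^2+7n\dim I^0$, which is false for large $n$.

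The second assertion follows by interchanging left and right throughout. One uses $h\mapsto hx-sh\in eB$, the depth defined by $J^iB$, right submodules, row vectors and the transposed block matrices; (S1)--(S3) are symmetric.
\end{proof}
\end{proposition}

\section{The algebraically closed case}\label{sec:closed}

\begin{theorem}\label{thm:separator}
Let $k$ be algebraically closed and $A$ tame. Let $M$ be a module whose injective envelope $I^0$ has dimension $w\ge3a$. Then there is a decomposition $I^0=I'\oplus I''$ with $\dim I',\dim I''\le\frac23w$ such that $(M\cap I')\oplus(M\cap I'')$ has codimension at most $16a$ in $M$.
\begin{proof}
Choose a map $x\colon I^0\to I^1$ to an injective module with kernel $M$. It suffices to find an idempotent $p\in H$ with
\[w/3<|p|\le2w/3\qquad\text{and}\qquad\rk\delta(p)\le16a.\]
Indeed, for $I'=pI^0$ and $I''=(1-p)I^0$ we have
\[(M\cap I')\oplus(M\cap I'')=\{m\in M\colon pm\in M\}=M\cap\ker\delta(p).\]

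Starting from $(H,V)$, apply Lemma~\ref{lem:step} until a stage with $B=0$ is reached. The primitive idempotents of $H$ have size at most $a\le w/3$. If the same bound $w/3$ holds at the last stage, a suitable sum $p$ of orthogonal primitive idempotents of that stage has the required size, and $\delta(p)=0$ by (S1).

Otherwise, let $(R',B')$ be the first stage with a primitive idempotent $e$ of size greater than $w/3$. Conjugate idempotents have the same size, so we may take $e=e_1+\dots+e_\ell$ as in Lemma~\ref{lem:step}. Each $e_i$ is primitive at the preceding stage, so $|e_i|\le w/3$. Hence some partial sum $f$ satisfies $w/3<|f|\le2w/3$. Choose a model $s$ of $e$ with $\rk(sf-fs)\le a$.

By Proposition~\ref{prop:five}, the local algebra $eR'e$ is spanned by products $hg$ with $g\in R'e$, $h\in eR'$ and
\[\rk(xg-gs)\le5a,\qquad\rk(hx-sh)\le5a.\]
One of these products is a unit $u$ of $eR'e$. Put $\tilde h=u^{-1}h$, so that $\tilde hg=e$ and $h(1-g\tilde h)=0$. Writing $\tilde hx=\tilde hxg\tilde h+\tilde hx(1-g\tilde h)$, we find
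\[\tilde hx-s\tilde h=\tilde h(xg-gs)\tilde h+u^{-1}(hx-sh)(1-g\tilde h),\]
which has rank at most $10a$. Now $p=gf\tilde h$ is an idempotent, and $|p|=|f|$ because $f=\tilde hpg$. Finally,
\[\delta(p)=(xg-gs)f\tilde h+g(sf-fs)\tilde h-gf(\tilde hx-s\tilde h)\]
has rank at most $5a+a+10a$.
\end{proof}
\end{theorem}

Proposition~\ref{prop:recursion} now applies with $c=16a$ and gives the following result. Together with Proposition~\ref{prop:lower}, it proves part~(3) of the Main Theorem.

\begin{theorem}\label{thm:closed}
Let $k$ be algebraically closed and $A$ tame. For $0<\eps\le1$, every $A$-module has an $(\eps,48a^2/\eps)$-decomposition.\qed
\end{theorem}

\section{Amenability of tame algebras}\label{sec:descent}

Now let $k$ be any field and $K=\bar k$. Applied to $M\otimes_kK$, Theorem~\ref{thm:closed} gives information only on a power $M^r$, with no control over $r$. To return to $M$ we need an approximate version of Hall's marriage theorem for spaces of linear maps. It is related to the comparison of commutative and non-commutative rank \cite{FR04}, and for infinite fields it uses an argument of Flanders \cite{Fla62}.

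\begin{lemma}\label{lem:hall}
Given $k$, $D$ and $\eta>0$, there is $q_0$ such that the following holds for all $q\ge q_0$. Let $Y,M$ be finite dimensional vector spaces with $\dim Y\le D$, and let $W\subseteq\Hom_k(Y,M)$ be a subspace. Suppose that for each subspace $Z\subseteq Y$, the span $WZ$ of its images has dimension at least $q\dim Z$. Then there are $\varphi_1,\dots,\varphi_q\in W$ such that $(\varphi_j)\colon Y^q\to M$ has a kernel of dimension at most $\eta q$.
\begin{proof}
For a tuple $(\varphi_j)_{j\in S}$ in $W$ put $U_S=\sum_{j\in S}\varphi_j(Y)$ and $Z_S=\{y\colon Wy\subseteq U_S\}$. Call $j$ \defined{good in $S$} if $Z_{S\setminus j}=Z_S$ and this space is the kernel of the map $Y\to M/U_{S\setminus j}$ induced by $\varphi_j$.

Let $|S|\le q$, let $G$ be the set of good indices and $Z=Z_S$. Suppose that $\sum_{j\in G}\varphi_j(y_j)\in WZ$. For each $j\in G$ we have $WZ\subseteq U_{S\setminus j}$, so $\varphi_j(y_j)\in U_{S\setminus j}$ and $y_j\in Z$. Thus $(Y/Z)^G$ embeds into $U_S/WZ$, and
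\[\dim U_S\ge\dim WZ+|G|\dim(Y/Z)\ge|G|\dim Y.\]
After padding the tuple with zeros, the kernel has dimension at most $(q-|G|)D$. So it is enough to achieve $|G|\ge q-O(\sqrt q)$, with a constant depending only on $k$ and~$D$. Write $[i]=\{1,\dots,i\}$.

\proofstep{Case $k$ infinite}
Choose $\varphi_1,\dots,\varphi_q$ in general position, so that for all $S\subseteq[q]$ the dimension of $U_S$ is maximal and that of $Z_S$ takes its generic value. The latter depends only on $|S|$, is non-decreasing, and is at most $D$. So it takes the same value at $i-1$ and $i$ for some $i$ with $q-D\le i\le q$.

Let $S=[i]$ and $j\in S$. Then $Z_{S\setminus j}=Z_S$, and $\varphi_j$ has maximal rank among the maps $Y\to M/U_{S\setminus j}$ induced by $W$. Modulo $U_{S\setminus j}$, every $\psi\in W$ therefore sends the kernel of $\varphi_j$ into its image, for otherwise some $\varphi_j+t\psi$ would have larger rank. Hence this kernel is contained in $Z_S$. It also contains $Z_{S\setminus j}$, so every $j\in S$ is good.

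\proofstep{Case $k$ finite}
Choose the $\varphi_j$ independently and uniformly at random, and let $p_i$ be the probability that $i$ is not good in $[i]$. We have $Z_{[i]}\ne Z_{[i-1]}$ for at most $D$ values of $i$. At any other $i$ which is not good in $[i]$, there is $y\in Y$ with
\[\beta:=\dim\bigl((Wy+U_{[i-1]})/U_{[i-1]}\bigr)>0\qquad\text{and}\qquad\varphi_i(y)\in U_{[i-1]}.\]
Fix $y$. Given the earlier choices, $\varphi_i(y)\in U_{[i-1]}$ has probability $|k|^{-\beta}$, and if it fails then $\beta$ drops. The expected number of such $i$ with a given value of $\beta$ is thus at most $|k|^{-\beta}/(1-|k|^{-\beta})\le2^{1-\beta}$. Summing over $\beta$ and $y$ gives $\sum_ip_i\le D+2|k|^D$.

Consequently $p_i=O(1/\sqrt q)$ for some $i$ with $q-\sqrt q\le i\le q$. By symmetry, the expected number of indices which are not good in $[i]$ is $ip_i=O(\sqrt q)$. Some outcome does at least this well.
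\end{proof}
\end{lemma}

Call a module \defined{$c$-bounded} if it has the form $\bigoplus_{i=1}^cY_i^{m_i}$ with $\dim_kY_i\le c$.

\begin{lemma}\label{lem:power}
Given $c\ge 1$ and $0<\eta<1$, there is $L$ with the following property. If, for some $r\ge1$, the module $M^r$ has a $c$-bounded submodule of codimension at most $\eta\dim M^r$, then $M$ has an $((a+2)\eta,L)$-decomposition.
\begin{proof}
Let $n=\dim M$, $q=\lfloor\eta n/c^2\rfloor$ and $D=2c^2/\eta$. Take $q_0\ge1$ from Lemma~\ref{lem:hall}. If $q<q_0$, then $n$ is bounded and $M$ itself will do. Otherwise, let $\bigoplus_iY_i^{m_i}$ be the given submodule and put $Y=\bigoplus_iY_i^{\lfloor m_i/(qr)\rfloor}$. Then $Y^{qr}$ is a summand of that submodule of codimension at most $c^2qr\le\eta rn$. Hence
\[(1-2\eta)n\le q\dim Y\le n,\qquad \dim Y\le n/q\le D.\]
Let $W=\Hom_A(Y,M)$. For any subspace $Z\subseteq Y$, the embedding $Y^{qr}\to M^r$ sends $Z^{qr}$ into $(WZ)^r$, so $\dim WZ\ge q\dim Z$. Lemma~\ref{lem:hall} yields a homomorphism $Y^q\to M$ with kernel of dimension at most $\eta q\le\eta n$. By Lemma~\ref{lem:kernel}, $M$ contains a direct sum of submodules of $Y$ of dimension at least $(1-2\eta-a\eta)n$.
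\end{proof}
\end{lemma}

The last ingredient extends the way companion matrices are cut up for the Kronecker quiver in \cite{Eck18}.

\begin{lemma}\label{lem:family}
Let $k'/k$ be a finite extension, $\eta>0$, and $T$ a module over $A\otimes_kk'[t]$ which is free of finite rank over $k'[t]$. There is $c$ such that for every finite dimensional $k'[t]$-module $N$, the $A$-module $T\otimes_{k'[t]}N$ has a $c$-bounded submodule of codimension at most $\eta\dim(T\otimes_{k'[t]}N)$.
\begin{proof}
Identify $T$ with $k'[t]^b$, so that $A$ acts by matrices with entries of degree at most some $d$. Let $T_m$ be the space of vectors of degree less than $m$. Put $l=m+d$, where $m$ is so large that $(m/l)(1-1/l)\ge1-\eta$. The $A$-module $Y=AT_m$ satisfies $T_m\subseteq Y\subseteq T_l$.

Write $N=\bigoplus_ik'[t]/(f_i)$ with monic $f_1\mid f_2\mid\cdots$, so that $T\otimes_{k'[t]} N=\bigoplus_iT/Tf_i$. If $\deg f_i\ge l^2$, the submodules $Yt^{jl}$ with $0\le j<\lfloor\deg f_i/l\rfloor$ map to independent copies of $Y$ in $T/Tf_i$. They account for at least the fraction $(m/l)(1-1/l)$ of its dimension. The remaining $f_i$ divide one another, so they take at most $l^2$ values; for these we keep all of $T/Tf_i$. Thus $c=l^2b[k':k]+1$ works.
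\end{proof}
\end{lemma}

\begin{theorem}\label{thm:tame}
Let $k$ be any field. If $A\otimes_kK$ is tame, then $A$ is of amenable representation type.
\begin{proof}
Fix $0<\eta<1/2$. Choose bimodules $T_1,\dots,T_p$ over $K[t]$ which parametrise the indecomposable $A\otimes_kK$-modules of dimension at most $48a^2/\eta$. They arise by scalar extension from bimodules $T_j'$ over $k'[t]$, for some finite extension $k'/k$ which does not depend on the module considered below.

Let $M\in\mods A$. By Theorem~\ref{thm:closed}, there is an embedding
\[\bigoplus_\alpha T_{j(\alpha)}\otimes_{K[t]}K[t]/(t-z_\alpha)\longrightarrow M\otimes_kK\]
whose image has codimension at most $\eta\dim_k M$. The $z_\alpha$ and the matrix of this embedding are defined over a finite extension $k''$ of $k'$. Let $r=[k'':k]$. As an $A$-module, $M\otimes_kk''\cong M^r$ thus has a submodule
\[\bigoplus_{j=1}^pT_j'\otimes_{k'[t]}N_j,\qquad N_j=\bigoplus_{j(\alpha)=j}k''[t]/(t-z_\alpha),\]
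of codimension at most $\eta\dim M^r$. By Lemma~\ref{lem:family}, $M^r$ has a $c$-bounded submodule of codimension at most $2\eta\dim M^r$, with $c$ independent of $M$. Lemma~\ref{lem:power} gives a $(2(a+2)\eta,L)$-decomposition of $M$, with $L$ independent of $M$.
\end{proof}
\end{theorem}

\section{Non-amenability of wild algebras}\label{sec:wild}

For this direction we show that modules with an $(\eps,L)$-decomposition have too few parameters to exhaust a wild category.

\begin{theorem}\label{thm:wild}
Let $k$ be a perfect field and $K=\bar k$. If $A\otimes_kK$ is wild, then $A$ is not of amenable representation type.
\begin{proof}
Let $T$ be a bimodule exhibiting wildness, of rank $b$ over $K\langle u,v\rangle$. It arises by scalar extension from a bimodule $T'$ over $k'\langle u,v\rangle$, where $k'/k$ has finite degree $r$. Fix $0<\eps<1/(ar^2b^2)$, and suppose that every $A$-module has an $(\eps,L)$-decomposition.

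Let $n\ge1$ and $N=rbn$. A pair $\omega\in\Mat_n(k')^2$ makes $(k')^n$ a $k'\langle u,v\rangle$-module, and tensoring with $T'$ gives an $A$-module $M_\omega$ of dimension $N$. In a basis adapted to an $(\eps,L)$-decomposition, $A$ acts on $M_\omega$ by matrices which vanish outside diagonal blocks of size at most $L$ and at most $\eps N$ final columns. There are at most $2^N$ such shapes. For each shape, the $a$-tuples of matrices of that shape form a vector space of dimension at most
\[P=a(LN+\eps N^2).\]

As $k'/k$ is separable, $\Omega=\Mat_n(k'\otimes_kK)^2$ is a product of $r$ copies of $\Mat_n(K)^2$. Let $\omega_1$ denote the component of $\omega\in\Omega$ belonging to the inclusion $k'\subseteq K$. The construction above extends to an algebraic family $(\overline M_\omega)_{\omega\in\Omega}$ of $A\otimes_kK$-modules, with $\overline M_\omega=M_\omega\otimes_kK$ for $\omega\in\Mat_n(k')^2$. The image of $(K^n,\omega_1)$ under $T\otimes-$ is a direct summand of $\overline M_\omega$, and a module of dimension $N$ has at most $2^N$ direct summands up to isomorphism. Therefore:
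\begin{itemize}
\item[$(*)$] while $\overline M_\omega$ stays in one isomorphism class, $\omega_1$ stays in a union of at most $2^N$ conjugacy classes under $\GL_n(K)$.
\end{itemize}

\proofstep{Case $k$ finite}
The $M_\omega$ fall into at most $2^N|k|^P$ isomorphism classes. By $(*)$ and the Noether--Deuring theorem, each class arises from at most $2^N|k'|^{n^2}$ pairs~$\omega$. So $|k'|^{2n^2}\le4^N|k|^P|k'|^{n^2}$, and $n^2\le P+2N$.

\proofstep{Case $k$ infinite}
For each shape, consider the constructible set of pairs $(\omega,z)$, where $\omega\in\Omega$ and $z$ is a tuple of matrices over $K$ of that shape describing $\overline M_\omega$ in some basis. By $(*)$, its fibre over each $z$ has dimension at most $(2r-1)n^2$. The projections of these sets to $\Omega$ cover $\Mat_n(k')^2$, which is Zariski dense. So $2rn^2\le P+(2r-1)n^2$, and $n^2\le P$.

\medskip
In both cases $n^2\le\eps ar^2b^2n^2+(aL+2)rbn$, which fails for large $n$.
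\end{proof}
\end{theorem}

Theorems~\ref{thm:tame} and~\ref{thm:wild} are parts (1) and (2) of the Main Theorem, and its last assertion follows from Drozd's theorem.

\begin{remarks}
With wildness defined by passing to $\bar k$, perfectness cannot be dropped from Theorem~\ref{thm:wild}. Let $p\ge3$, $k=\mathbb F_p(\alpha,\beta)$ and $A=k(\alpha^{1/p},\beta^{1/p})$. Then $A$ is a field, hence amenable, whereas $A\otimes_kK\cong K[u,v]/(u^p,v^p)$ is wild.

If $k$ is not algebraically closed, the proof of Theorem~\ref{thm:tame} gives no explicit bound for $L_\eps$, because it depends on the families $T_j$ and their field of definition. We do not know whether $L_\eps=O(1/\eps)$ holds in this case too.
\end{remarks}

\end{document}
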